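\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newcommand\fg{{\mathfrak g}}
\newcommand\fl{{\mathfrak l}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fq{{\mathfrak q}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cV{{\mathcal V}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

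\begin{document}
\title[Hodge--Riemann relations for global sections]{On the Hodge--Riemann relations for global sections of Hodge modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hermitian form obtained by integrating the polarization of a twisted Hodge module on a projective manifold. We show that if the Hodge--Riemann relations hold for the modules supported at a point, then they hold for all polarized Hodge modules. As applications, we prove the main conjecture of Schmid and Vilonen for arbitrary polarized Hodge modules, with no equivariance, and extend it to the weakly fair range on partial flag varieties and to abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}
The central difficulty in the theory of unitary representations is to find the signs of an invariant Hermitian form. In \cite{SV12}, Schmid and Vilonen proposed a geometric answer whose scope goes well beyond real groups. Take \emph{any} polarized Hodge module on a flag variety, twisted by a dominant real weight. Its global sections carry a Hodge filtration, and a Hermitian form given by integrating the polarization. They conjectured that the form is nondegenerate on each step of the filtration, and that its sign alternates from one step to the next (Conjecture \ref{conj-sv}).

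\smallskip
For a module supported at a point, the conjecture was announced in \cite{SV12}. It was proved for these modules and for discrete series in \cite{C22}, and for tempered representations in \cite{DV22b}. In \cite{DV23}, Davis and Vilonen proved a vanishing theorem for the Hodge filtration, and showed that the filtration of a Harish-Chandra module determines the signature on each $K$-type. As they point out, this is weaker than the conjecture in two respects: it needs the group $K$, and it does not give nondegeneracy on the filtration. Their argument deforms a module to a tempered one, and a general Hodge module has no such deformation.

\smallskip
We show that neither the group nor the flag variety is needed. Call a metric {\bf alternating} if the expected signs hold for the modules supported at a point. This is a condition on its Taylor coefficients (Definition \ref{def-alt}).

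\begin{theorem}\label{thm-main}
Let $X$ be a smooth complex projective variety, $L$ a real line bundle on $X$, and $h$ an alternating metric on $L^{-1}$.
\begin{itemize}
\item[(a)] For every $L$-twisted mixed Hodge module $\cM$, one has $H^i(X,F_p\cM)=0$ for all $i>0$ and all $p$.
\item[(b)] If $\cM$ is polarized of weight $w$, then the integral form on $\Gamma(\cM)$ satisfies
\[(-1)^{p+w}(x,x)>0\qquad\text{for all }\ 0\neq x\in F_p\Gamma(\cM)\cap\big(F_{p-1}\Gamma(\cM)\big)^{\perp}.\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-main}
The conjecture of Schmid and Vilonen holds for all polarized Hodge modules on the flag variety. The same statement holds on partial flag varieties throughout the weakly fair range, and on abelian varieties and projective spaces whenever $L^{-1}$ is ample.
\end{corollary}

On the full flag variety, part (a) is the vanishing theorem of \cite{DV23}, of which we obtain a new proof. On abelian varieties with an integral twist it is in \cite{PS13}. Our main concern is part (b). Since it applies to modules with arbitrary singularities, it also computes the signatures of the regularized integrals $\int P\overline{P'}|g|^{2s}$ in terms of Hodge ideals (Corollary \ref{cor-ideals}).

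\smallskip
The plan of the proof is taken from Wong's work on $U(p,q)$ \cite{W22}. He reduces to a class of {\bf fundamental} modules, moves a continuous parameter while the Jantzen filtration controls the form on the lowest levels, and then decides the sign by a Dirac inequality. Here the levels are those of the Hodge filtration, the fundamental modules are those with no unipotent local monodromy, and the parameter moves only slightly. Jantzen forms of Hodge modules come from \cite{DV22a,DV23}. The step that makes the plan work is the following. A Dirac inequality turns the sheaf of differential operators into a polarized variation of Hodge structure of infinite rank. Its harmonic theory then gives a \emph{lower bound} for $|(x,x)|$ which survives the deformation.

\medskip
Section \ref{sec-prelim} fixes conventions and states the conjecture. Section \ref{sec-methods} contains the Dirac inequality and the facts on Jantzen filtrations. Section \ref{sec-forms} describes global sections by differential forms, and Section \ref{sec-fund} treats the fundamental case. Theorem \ref{thm-main} is proved in Section \ref{sec-general}, and Corollary \ref{cor-main} in Section \ref{sec-sv}.

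\section{Preliminaries}\label{sec-prelim}
\subsection{Twisted Hodge modules}
A {\bf real line bundle} is a formal product $L=\bigotimes L_i^{c_i}$ of line bundles with $c_i\in\mathbb R$. A {\bf chart} is a Zariski open set on which the $L_i$ are trivialized. The transition functions of $L$ are multivalued, but their absolute values are well defined, and so is conjugation by them. This gives the sheaf $\cD$ of differential operators on $L$, filtered by order, and a smooth line bundle $|L|^2$ on whose sections $\cD$ and $\overline{\cD}$ act.

An {\bf $L$-twisted (mixed) Hodge module} is a right $\cD$-module which is a complex (mixed) Hodge module in each chart, compatibly on overlaps. We use the theory of \cite{Sa90,SS} as recalled in \cite[\S2]{DV23}, except that our modules are right modules. A polarization $S$ assigns to two local sections a distribution on the sections $\varphi$ of $|L|^2$. It is Hermitian and nondegenerate, and
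\[\langle S(mP,m'P'),\varphi\rangle=\langle S(m,m'),P\overline{P'}\varphi\rangle\qquad(P,P'\in\cD).\]

Morphisms of mixed Hodge modules are strict for $F$. A polarized Hodge module is an orthogonal sum of modules with strict support. Suppose $\cM$ has weight $w$ and strict support $Z$ of dimension $n$. Away from a hypersurface, $\cM$ is the direct image of $\omega_Z\otimes\cV$, where $\cV$ is a polarized variation of Hodge structure twisted by $L^{-1}$. Our normalizations are as follows. We put $F_p(\omega_Z\otimes\cV)=\omega_Z\otimes F_{p+n}\cV$, the flat form $S$ on $\cV$ has sign $(-1)^{w-n+a}$ on $F_a\cV\cap(F_{a-1}\cV)^\perp$, and
\begin{equation}\label{eq-generic}
\big\langle S\big((\eta\otimes e)P,(\eta'\otimes e')P'\big),\varphi\big\rangle
= i^{n^2}\int_Z \eta\wedge\overline{\eta'}\;S(e,e')\;P\overline{P'}\varphi .
\end{equation}

\subsection{Hermitian forms and alternating metrics}
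\begin{definition}
Let $V$ be a vector space with a Hermitian form and an increasing exhaustive filtration by finite dimensional subspaces, zero in low degree. Put $V_a=F_aV\cap(F_{a-1}V)^\perp$. We say $V$ is {\bf polarized of weight $w$ up to level $p$} if $(-1)^{a+w}$ times the form is positive definite on $V_a$ for all $a\le p$. It is {\bf polarized} if this holds for all $p$.
\end{definition}
By induction on $p$, the form is then nondegenerate on $F_pV$, and $F_pV=\bigoplus_{a\le p}V_a$. Tensor products of polarized spaces are polarized.

A metric on $L^{-1}$ is a smooth positive section $h$ of $|L|^2$. The {\bf integral form} on $\Gamma(\cM)=\Gamma(X,\cM)$ is
\[(x,y)=\langle S(x,y),h\rangle,\]
and we put $F_p\Gamma(\cM)=\Gamma(F_p\cM)$. For any smooth section $\varphi$ of $|L|^2$, set
\[Q_\varphi(P,P')=P\overline{P'}\varphi.\]
View $\cD$ as a vector bundle of infinite rank, with the twisted connection given by left multiplication. Then $Q_\varphi$ is a \emph{flat} sesquilinear form on $\cD$ with values in $|L|^2$.

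\begin{definition}\label{def-alt}
The metric $h$ is {\bf alternating to order $N$} if, on every fibre of $\cD$, the form $Q_h$ is polarized of weight $0$ up to level $N$. It is {\bf alternating} if this holds for all $N$.
\end{definition}
In coordinates, $Q_h$ is the matrix $(\partial^\alpha\overline\partial{}^\beta h)$, filtered by $|\alpha|$. By \eqref{eq-generic}, $h$ is alternating exactly when Theorem \ref{thm-main}(b) holds for the modules supported at a point.

\begin{example}\label{eg-alt}
At the origin of $\mathbb C^n$, the matrices of $e^{-|z|^2}$ and $(1+|z|^2)^{-c}$ are diagonal, with entries $(-1)^{|\alpha|}\alpha!$ and $(-1)^{|\alpha|}\alpha!\,c(c+1)\cdots(c+|\alpha|-1)$. So the first is polarized, and the second is polarized for $c>0$.
\end{example}

\subsection{Schmid and Vilonen's conjecture}
Let $G$ be a simply connected complex semisimple group with compact form $G_c$, and let $X$ be its flag variety. For a real weight $\lambda$, take $L=\cO(-\lambda-\rho)$, where dominant weights give nef line bundles. Right $\cD$-modules are then the left $\cD_\lambda$-modules of Beilinson and Bernstein. Let $h$ be $G_c$-invariant, so that the integral form is the one defined in \cite{SV12}.

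\begin{conjecture}[{\cite[Conjecture 5.12]{SV12}, see also \cite[\S1]{DV23}}]\label{conj-sv}
If $\lambda$ is dominant and $\cM$ is a polarized twisted Hodge module of weight $w$, then $\Gamma(\cM)$ is polarized of weight $w$.
\end{conjecture}
With left modules the index $p$ is shifted by $\dim X$, and the sign reads $(-1)^{p+\dim X-w}$.

\section{Methods for determining signatures}\label{sec-methods}
\subsection{A Dirac inequality}
Let $\fq=\fl+\fn$ be a parabolic subalgebra of $\fg$, with $\fl$ stable under conjugation with respect to $G_c$, and let $\fn^-$ be the opposite nilradical. A real character $\lambda$ of $\fl$ is {\bf weakly fair} if $\langle\lambda,\alpha\rangle\ge0$ for all roots $\alpha$ of $\fn$. Let
\[M=U(\fg)\otimes_{U(\fq)}\mathbb C_{-\lambda-\rho(\fn)},\]
with its Poincar\'e--Birkhoff--Witt filtration $F$. Let $Q$ be a $\mathrm{Lie}(G_c)$-invariant Hermitian form on $M$ which is positive on $F_0M$. For a Borel subalgebra, the next statement is the case of Conjecture \ref{conj-sv} proved in \cite{C22}.

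\begin{proposition}\label{prop-dirac}
If $\lambda$ is weakly fair, then $M$ is polarized of weight $0$.
\end{proposition}
\begin{proof}
Let $C^k=\bigwedge^k\fn^-\otimes M$ and $F_pC^k=\bigwedge^k\fn^-\otimes F_{p-k}M$. Give $C^k$ the form $B=(-1)^k\langle\,,\rangle\otimes Q$, where $\langle\,,\rangle$ is the inner product defined by the Killing form and $G_c$. The boundary map $d$ of $\fn^-$-homology preserves $F$, and $\Gr d$ is the Koszul differential.

The map $d$ has a $B$-adjoint $\delta$, namely minus Kostant's operator $\partial^*$. Each term of $\delta$ acts on $M$ by the identity or by an element of $\fn$. As $\fq$ preserves $F_aM$, we get $\delta F_p\subset F_{p+1}$. Kostant's formula \cite[Theorem 5.7]{K61} for $d\delta+\delta d$ is an identity in $U(\fg)\otimes\mathrm{End}(\bigwedge\fn^-)$; it computes the square of the cubic Dirac operator \cite{HPR06}. On the $\fl$-isotypic component of highest weight $-\lambda-\rho(\fn)-\beta$, it says that $d\delta+\delta d$ is a scalar $c$, equal to a positive multiple of
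\[|\rho(\fl)-\lambda-\beta|^2-|\rho(\fl)-\lambda|^2=|\beta|^2+2\langle\lambda,\beta\rangle+2\langle\rho(\fl),-\beta\rangle .\]
Here $\beta$ is a sum of roots of $\fn$, and $-\beta$ is $\fl$-dominant. So $c>0$ when $\beta\ne0$.

Let $p\ge1$, and suppose $M$ is polarized up to level $p-1$. For $q-k\le p-1$, put $C^k_q=\bigwedge^k\fn^-\otimes M_{q-k}$; the form $B$ has sign $(-1)^q$ on it. Let $0\neq m\in M_p$. Distinct $\fl$-isotypic components are orthogonal, so we may assume that $m$ lies in one of them. Then $\beta\ne0$.

Let $d_0:C^2_p\to C^1_p$ be $d$ followed by the orthogonal projection from $F_pC^1$. The Koszul map $C^1_p\to\Gr_pM$ is onto and kills the image of $d_0$. So there is $x\in C^1_p$, of the same $\fl$-type as $m$, with
\[dx\equiv m \bmod F_{p-1}M,\qquad x\perp\mathrm{im}\,d_0 .\]
For $y\in F_pC^2$ we have $B(\delta x,y)=B(x,dy)=0$. Hence $\delta x\in C^2_{p+1}$. For $z\in F_{p-2}M$ we have $\delta z\in F_{p-1}C^1$, so $Q(dx,z)=B(x,\delta z)=0$. Hence $dx=m+m'$ with $m'\in M_{p-1}$. Kostant's formula now reads
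\[Q(m,m)+Q(m',m')+B(\delta x,\delta x)=c\,B(x,x).\]
The second and third terms are zero or have sign $(-1)^{p+1}$. Therefore
\[(-1)^pQ(m,m)\ \ge\ c\,(-1)^pB(x,x)>0.\qedhere\]
\end{proof}

\subsection{Jantzen filtration}\label{subsec-jantzen}
Let $\cM$ be polarized of weight $w$, with strict support $Z$ of dimension $n\ge1$. Choose an ample line bundle $A$, a metric $\|\cdot\|$ on it, and a section $g$ of $A$ as follows. Put $X^\circ=\{g\ne0\}$. We require that $Z^\circ=Z\cap X^\circ$ be nonempty and smooth, and that $\cM^\circ=\c M|_{X^\circ}$ come from a variation $\cV$ on $Z^\circ$. Let $j:X^\circ\to X$ be the inclusion.

For $s\in\mathbb R$, put $L_s=L\otimes A^{-s}$. The section $g$ identifies $L_s$ with $L$ over $X^\circ$. Write $g^s\cM^\circ$ for $\cM^\circ$ viewed as an $L_s$-twisted module, and $h_s$ for the smooth metric on $L_s^{-1}$ which equals $\|g\|^{2s}h$ over $X^\circ$. Put
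\[\cA_s=j_!(g^s\cM^\circ),\qquad \cA=\cA_0 .\]
With $s$ an indeterminate, we also have in each chart the mixed Hodge modules
\[\cA^{(m)}=j_!\big(g^s\cM^\circ[s]/s^m\big),\qquad\cB^{(m)}=j_*\big(g^s\cM^\circ[s]/s^m\big),\]
on which $s$ raises $F$ by one. They glue to filtered sheaves on $X$. Let $J_0=\cA$, and for $k\geq 1$ let $J_k$ be the image of $\ker(\cA^{(k)}\to\cB^{(k)})$ in $\cA$. Put $\cN_k=J_k/J_{k+1}$.

\begin{theorem}[{\cite{BB93}; \cite[Theorem 1.2]{DV22a}, in the general form of \cite[\S3]{DV23}}]\label{thm-jantzen}\
\begin{itemize}
\item[(a)] The filtration $J$ is finite, and $\cN_k$ is pure of weight $w-k$. One has $\cN_0=\cM$, and $\cN_k$ is supported on $Z\setminus Z^\circ$ for $k\ge1$.
\item[(b)] Let $x,y$ be sections of $\varprojlim\cA^{(m)}$ whose restrictions $x(s),y(s)$ to $X^\circ$ are polynomial in $s$. The meromorphic continuation of the distribution $|g|^{2s}S(x(s),y(s))$ is regular at $s=0$. It is $O(s^k)$ if $x$ maps to zero in $\cB^{(k)}$. If $y$ does too, then the coefficient of $s^k$ is, up to sign, a polarization of $\cN_k$ evaluated on the images of $x$ and $y$. For $k=0$ this polarization is $S$, with sign $+$.
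\item[(c)] For small $\eps\ne0$, $\cA_\eps=j_*(g^\eps\cM^\circ)$ is pure of weight $w$. Its polarization is the value at $s=\eps$ of the continuation of $|g|^{2s}S$.
\end{itemize}
\end{theorem}

Our strategy can now be described. For small $\eps<0$ the module $\cA_\eps$ is fundamental, and we prove an inequality for its integral form with a constant independent of $\eps$. Theorem \ref{thm-jantzen} then lets us put $\eps=0$, one level at a time.

\section{Global sections and differential forms}\label{sec-forms}
We keep the notation of Section \ref{subsec-jantzen}.

\subsection{The logarithmic complex}
Choose $f:Y\to X$, with $Y$ smooth and projective, which maps $Y$ birationally onto $Z$ and is an isomorphism over $Z^\circ$. We may assume that $D=Y\setminus Z^\circ$ is a simple normal crossing divisor. Let $\overline\cV$ be the Deligne extension of $\cV$ to $Y$ whose residues have eigenvalues in $(0,1]$. By the nilpotent orbit theorem, $F$ extends to a filtration of $\overline\cV$ by subbundles (see \cite{De23} for complex variations). The twists cancel in
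\[E=\overline\cV\otimes f^*\cD,\]
which therefore has an ordinary flat logarithmic connection $\nabla$. Give $E$ the tensor product filtration, and put
\[\cK^r=\Omega_Y^r(\log D)\otimes E,\qquad F_\ell\cK^r=\Omega^r_Y(\log D)\otimes F_{\ell+r}E .\]
This is a filtered complex, and $f^{-1}\cD$ acts on it from the right.

\begin{lemma}\label{lem-log}\
\begin{itemize}
\item[(a)] $Rf_*F_\ell\cK[n]=F_\ell\cA$, compatibly with the action of $\cD$. Over $X^\circ$, the form $\eta\otimes e\otimes P$ has class $(\eta\otimes e)P$.
\item[(b)] For small $\eps<0$, the residues of $g^\eps\cV$ on $\overline\cV$ have eigenvalues in $(0,1)$, and $\Gr^F_\ell\cA_\eps\cong\Gr^F_\ell\cA$ for all $\ell$.
\item[(c)] For $m\gg0$, the sheaf $F_\ell\cA^{(m)}$ is independent of $m$. A section $x$ of it restricts to a polynomial $x(s)$ on $X^\circ$, and $x(\eps)$ is a section of $F_\ell\cA_\eps$ for $\eps$ as in (b).
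\end{itemize}
\end{lemma}
\begin{proof}
We may work in a chart. Consider an admissible variation of mixed Hodge structure on $Z^\circ$ and its $!$-extension to $Y$. By \cite[Proposition 3.11]{Sa90}, the de Rham complex of the latter is equivalent, as a filtered differential complex, to the logarithmic complex of the Deligne extension with eigenvalues in $(0,1]$. So $Rf_*F_\ell\cK[n]$ computes the filtered direct image of the $!$-extension of $\omega\otimes\cV$. That direct image is strict because $f$ is projective. It is $\cA$, placed in degree $0$, because $Z^\circ$ is affine. This proves (a).

Passing to $g^\eps\cV$ adds $\eps\,d\log g$ to the connection. This lowers all the residues slightly, and it does not change $\Gr^F\cK$. So (b) follows from (a).

For (c), apply the same description to $g^s\cV[s]/s^m$, whose extension is $\overline\cV[s]/s^m$. As $s$ raises $F$ by one, $F_\ell$ of the logarithmic complex consists of polynomials of bounded degree, and is independent of $m\gg0$. Putting $s=\eps$ maps it to $F_\ell$ of the complex for $g^\eps\cV$.
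\end{proof}

\subsection{Harmonic forms}\label{subsec-harmonic}
Suppose $h$ is alternating. Then $S\otimes Q_h$ is a flat Hermitian form on $E|_{Z^\circ}$, and every fibre is polarized of weight $w-n$. So $E|_{Z^\circ}=\bigoplus E_a$ is a polarized variation of Hodge structure in which each $E_a$ has finite rank. We give it the Hodge metric.

An $(r,q)$-form with values in $E_a$ is said to have {\bf level} $a-r$. \emph{All forms considered will have finitely many nonzero components.} By Griffiths transversality and flatness of the form, $\nabla=\nabla'+\nabla''$, where $\nabla''$ preserves the level and $\nabla'$ lowers it by one.

Fix a complete K\"ahler form $\omega$ of Poincar\'e type on $Z^\circ$, constructed as in \cite[\S3]{Z79}. It can be written
\begin{equation}\label{eq-omega}
\omega=\omega_0+\overline\partial\beta,
\end{equation}
where $\omega_0$ is a K\"ahler form on $Y$, $\beta$ is a $(1,0)$-form, and both are bounded with respect to $\omega$. Deligne's K\"ahler identities \cite[\S2]{Z79} say that
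\[\Delta:=\Delta_\nabla=2\Delta_{\nabla'}=2\Delta_{\nabla''},\]
and that $\Delta$ commutes with $\omega\wedge$ and its adjoint. They are local computations involving only neighbouring $E_a$, so they hold here. In particular $\Delta$ preserves the level.

The $\nabla''$-complex splits into complexes of finite rank, according to $a-r$. So does the $\nabla'$-complex, according to $a+q$. The usual $L^2$ theory on a complete manifold \cite{G54,Ch73} therefore applies. At each level $\Delta$ is essentially self-adjoint, and $L^2$ harmonic forms are killed by $\nabla'$, $\nabla''$ and their adjoints. Let $\Pi$ be the orthogonal projection onto $L^2$ harmonic forms. For $n$-forms that are $L^2$ over the support of a smooth section $\varphi$ of $|L|^2$, put
\[I_\varphi(u,v)=i^{n^2}\int_{Z^\circ}(S\otimes Q_\varphi)(u\wedge\overline v).\]
This converges, because $Q_\varphi$ is bounded on each $F_a\cD$.

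\begin{lemma}\label{lem-harm}\
\begin{itemize}
\item[(a)] Let $u$ be a smooth $(n-1)$-form and $v$ a smooth closed $n$-form. If $u$, $\nabla u$ and $v$ are $L^2$ over the support of $\varphi$, then $I_\varphi(\nabla u,v)=0$ and $I_\varphi(v,\nabla u)=0$.
\item[(b)] The space of $L^2$ harmonic $n$-forms is the direct sum of the spaces
\[\omega^k\wedge\{\text{primitive harmonic $(n-2k)$-forms of level $\ell+k$}\}.\]
These are $I_h$-orthogonal, and $I_h$ is definite on each. If $v$ is a primitive $n$-form of level $\ell$, then $I_h(v,v)=(-1)^{\ell+w}\|v\|^2$.
\item[(c)] Let $u$ be a smooth closed $L^2$ form of level $\le p$. Then $u-\Pi u$ is an $L^2$ limit of forms $\nabla w_t$ of level $\leq p$, with $w_t$ smooth and $L^2$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) As $S\otimes Q_\varphi$ is flat, each integrand is the differential of an $L^1$ form, and is itself $L^1$. Apply Gaffney's theorem \cite{G54}.

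(b) This is the pointwise Lefschetz decomposition, which commutes with $\Delta$, together with the pointwise Hodge--Riemann relations. For a primitive form of type $(r,q)$ with values in $E_a$ and $r+q\equiv n\bmod 2$, the sign is $(-1)^q(-1)^{w-n+a}=(-1)^{w+a-r}$.

(c) On compactly supported forms, $e^{-t\Delta}$ commutes with the adjoints of $\nabla'$ and $\nabla''$. By duality and completeness, $e^{-t\Delta}u$ is closed. So $U_t=\int_0^te^{-\tau\Delta}u\,d\tau$ is closed, and
\[u-e^{-t\Delta}u=\Delta U_t=\nabla\nabla^*U_t .\]
The form $w_t=\nabla^*U_t$ is smooth and $L^2$, and $e^{-t\Delta}u\to\Pi u$ as $t\to\infty$.
\end{proof}

\begin{remark}\label{rmk-order}
The harmonic theory of forms of level $\le p$ involves only those $E_a$ with $a$ bounded in terms of $p$ and $n$. It therefore suffices that $h$ be alternating to some order $N(p)$, which depends only on $p$, $n$ and the lowest index of $F$ on $\cV$. Beyond that order, any smooth metric on $\cD$ can be used to define square integrability.
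\end{remark}

\section{Fundamental Case}\label{sec-fund}
\begin{definition}
We call $\cM$ {\bf fundamental} (for the chosen $g$ and $Y$) if all the residues of $\overline\cV$ have eigenvalues in $(0,1)$.
\end{definition}
In this case the $!$- and $*$-extensions agree on $Y$, hence on $X$, and $\cM=\cA$. By Lemma \ref{lem-log}(b), $\cA_\eps$ is fundamental for every $\cM$ and small $\eps<0$.

\begin{theorem}\label{thm-fund}
Let $\cM$ be fundamental, and let $h$ be alternating to order $N(p)$.
\begin{itemize}
\item[(a)] $H^i(X,\Gr^F_\ell\cM)=0$ for $i>0$ and $\ell\le p$.
\item[(b)] Let $x\in F_p\Gamma(\cM)$ be orthogonal to $F_{p-1}\Gamma(\cM)$. There is an $L^2$ harmonic $n$-form $v$ of level $p$ such that
\[(-1)^{p+w}(x,x)=\|v\|^2\qquad\text{and}\qquad\langle S(a,x),\varphi\rangle=I_\varphi(u_a,v).\]
Here $a$ is any section of $\cM$ over an open set $U\subset X^\circ$, $u_a$ is a holomorphic $n$-form representing it, and $\varphi$ is compactly supported in $U$.
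\end{itemize}
\end{theorem}

\subsection{Square integrable forms as currents}
Tensor $\cK$ over $\cO_Y$ with the smooth $(0,q)$-forms on $Y$, or with the currents of type $(0,q)$. This gives filtered fine resolutions $\cS\subset\cC$ of $\cK$ in the analytic topology. By Lemma \ref{lem-log}(a) and GAGA, for $U\subset X$ open,
\begin{equation}\label{eq-dolb}
H^{n+i}\big(F_\ell\cS(f^{-1}U)\big)=H^{n+i}\big(F_\ell\cC(f^{-1}U)\big)=H^i(U,F_\ell\cM).
\end{equation}
The same holds for $\Gr_\ell^F$, where the differential is $\nabla''$ over $Z^\circ$.

Take local coordinates with $D=\{z_1\cdots z_l=0\}$, and put $\zeta=|z_1\cdots z_l|$. Consider a frame of $\overline\cV$ adapted to the residues. Its vectors have Hodge norm $\prod|z_i|^{\alpha_i}$ up to powers of logarithms, where the $\alpha_i$ are the eigenvalues, and the dual frame satisfies the dual estimate \cite{CKS86,Mo07}. All the $\alpha_i$ lie in $(0,1)$. So there is $\kappa>0$ such that the Hodge metric and any smooth metric $|\cdot|_0$ on $F_aE$ satisfy
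\begin{equation}\label{eq-norm}
C^{-1}\zeta^{1-\kappa}|e|_0\le|e|\le C\zeta^{\kappa}|e|_0 .
\end{equation}

\begin{lemma}\label{lem-current}
Sections of $\cS$ are $L^2$, locally on $Y$. An $L^2$ form $u$ of level $\le\ell$ defines a section $[u]$ of $F_\ell\cC$, which depends continuously on $u$. If $u$ is smooth and $\nabla u$ is $L^2$, then $\nabla[u]=[\nabla u]$. The same holds for $\nabla''$ in $\Gr^F_\ell\cC$.
\end{lemma}
\begin{proof}
Expand forms in a frame of $E$ and in the forms $dz_i/z_i$, $d\overline z_i/\overline z_i$ $(i\le l)$ and $dz_i$, $d\overline z_i$ $(i>l)$. Up to powers of logarithms, these have norm $1$, and the volume form is $\zeta^{-2}$ times Lebesgue measure. The first claim follows from the upper bound in \eqref{eq-norm}.

If $u$ is $L^2$, the lower bound shows that each coefficient $c$ of $u$ has $c\,\zeta^{-\kappa/2}\in L^2$ for Lebesgue measure. Since $\zeta^{\kappa/2-1}\in L^2$, we get $c/\zeta\in L^1$, with norm at most a constant times $\|u\|$. This defines $[u]$. Take cutoff functions $\chi_t$ which vanish near $D$, equal $1$ outside shrinking neighbourhoods of $D$, and have $d\chi_t$ bounded in the logarithmic frame. Then $[d\chi_t\wedge u]\to0$ by dominated convergence. This gives the last two claims.
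\end{proof}

By \eqref{eq-dolb}, a smooth closed $L^2$ $n$-form $v$ of level $\le\ell$ has a class
\[\psi(v)\in F_\ell\Gamma(\cM).\]
No nonzero section of $\cM$ vanishes on $X^\circ$. Hence $\psi(v)=0$ if $v$ is locally exact on $Z^\circ$.

\begin{lemma}\label{lem-pair}
Let $v$ be as above. Let $u\in F_k\cS^n(f^{-1}U)$ be closed, with class $a\in F_k\cM(U)$. For $\varphi$ compactly supported in $U$,
\[\langle S(a,\psi(v)),\varphi\rangle=I_\varphi(u,v).\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem-harm}(a), the right side depends only on $a$. Let $T(a)$ be the distribution given by the difference of the two sides. Since $I_\varphi(uP,v)=I_{P\varphi}(u,v)$, the map $T$ is $\cD$-linear.

Over a small open subset of $X^\circ$, we may replace $u$ and $v$ by cohomologous holomorphic $n$-forms. The identity is then \eqref{eq-generic}. So $T(a)$ is supported on $\{g=0\}$, and locally $T(ag^m)=0$ for $m\gg0$. If $a_1,\dots,a_r$ generate $\cM$ locally, so do $a_1g^m,\dots,a_rg^m$, because $\cM=j_!\cM^\circ$ has no nonzero quotient supported on $\{g=0\}$. Hence $T=0$.
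\end{proof}

\subsection{Proof of Theorem \ref{thm-fund}(a)}
Represent a class in $H^i(X,\Gr^F_\ell\cM)$ by a closed section of $\Gr^F_\ell\cS^{n+i}$. This is a $\nabla''$-closed $L^2$ form $u$ of level $\ell$. By \eqref{eq-dolb}, it suffices to show that $[u]$ is exact in $\Gr^F_\ell\cC(Y)$.

The form $u-\Pi u$ is an $L^2$ limit of forms $\nabla''\xi$ with $\xi$ smooth and compactly supported. The complex $\Gr^F_\ell\cC(Y)$ has finite dimensional cohomology, so its differential has closed image. Thus $[u-\Pi u]$ is exact.

By the Lefschetz isomorphism on harmonic forms, $\Pi u=\omega^i\wedge v$, where $v$ is an $L^2$ harmonic form of degree $n-i$ and level $\ell+i$. By \eqref{eq-omega}, $\omega^i=\omega_0^i+\overline\partial\beta'$ with $\beta'$ bounded. Therefore
\[\Pi u=\omega_0^i\wedge v+\nabla''(\beta'\wedge v).\]
The second term gives an exact current, by Lemma \ref{lem-current}. The closed current $[v]$ is exact, because $H^{-i}(X,\Gr^F_{\ell+i}\cM)=0$. As $\omega_0$ is smooth and closed on $Y$, the current $\omega_0^i\wedge[v]$ is exact too. \qed

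\subsection{Proof of Theorem \ref{thm-fund}(b)}
Represent $x$ by a closed $u\in F_p\cS^n(Y)$, and put $v=\Pi u$. It has level $\le p$. By Lemma \ref{lem-harm}(a) and (c),
\[I_\varphi(u',v)=I_\varphi(u',u)\]
for every smooth closed $u'$ which is $L^2$ over the support of $\varphi$. Lemma \ref{lem-pair}, applied with $\psi(u)=x$, now gives the formula for $\langle S(a,x),\varphi\rangle$. It also gives $(x,x)=I_h(u,u)=I_h(v,v)$.

Let $v'$ be any $L^2$ harmonic $n$-form of level $\le p$. The same two facts give
\[I_h(v,v')=I_h(u,v')=(x,\psi(v')).\]
If $v'$ has level $<p$, then $\psi(v')\in F_{p-1}\Gamma(\cM)$, and this vanishes. If $v'=\omega\wedge v''$ with $v''$ harmonic, then $v'$ is locally exact, and it vanishes again. By Lemma \ref{lem-harm}(b), $v$ is primitive of level $p$, and $I_h(v,v)=(-1)^{p+w}\|v\|^2$. \qed

\section{Proof of the main theorem}\label{sec-general}
Both parts are proved by induction on the dimension $n$ of the support. By strictness, part (a) passes to extensions. Both parts pass to orthogonal sums. So we may assume that $\cM$ is polarized with strict support $Z$. If $n=0$, then (a) is clear and (b) is the hypothesis on $h$. Let $n\ge1$, and fix $p$.

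Since $X$ is compact, being alternating to a fixed order is an open condition. So $h_\eps$ is alternating to order $N(p)$ for small $\eps<0$, and Theorem \ref{thm-fund} applies to $\cA_\eps$ and $h_\eps$. We write $(\,,\,)_\eps$ for their integral form.

\medskip
\noindent{\it Proof of Theorem \ref{thm-main}(a).}
By Theorem \ref{thm-fund}(a) and Lemma \ref{lem-log}(b), the sheaves $\Gr^F_\ell\cA\cong\Gr^F_\ell\cA_\eps$ have no higher cohomology for $\ell\le p$. So $F_p\cA$ has none, and
\begin{equation}\label{eq-dim}
\dim F_\ell\Gamma(\cA_\eps)=\dim F_\ell\Gamma(\cA)\qquad(\ell\le p).
\end{equation}
The module $J_1$ has smaller support, so $F_pJ_1$ has no higher cohomology. The claim follows from the exact sequence $0\to F_pJ_1\to F_p\cA\to F_p\cM\to0$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thm-main}(b).}
Part (a) is now available for all modules. By induction on $n$, the spaces $\Gamma(\cN_k)$ with $k\ge1$ are polarized. By induction on $p$, we may assume that $\Gamma(\cM)$ is polarized up to level $p-1$. Let $0\ne x_0\in F_p\Gamma(\cM)$ be orthogonal to $F_{p-1}\Gamma(\cM)$.

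\smallskip
\noindent{\bf Step 1: lifting.} We claim that every element of $F_\ell\Gamma(\cN_k)$ lifts to a global section $y$ of $F_\ell\cA^{(m)}$, $m\gg0$, which maps to zero in $\cB^{(k)}$. Indeed, $\ker(\cA^{(m)}\to\cB^{(k)})$ maps onto $\cN_k$, strictly for $F$. The kernel of this surjection is filtered by its intersections with the $s^i\cA^{(m)}$. The graded pieces are killed by $s$, so they are $L$-twisted mixed Hodge modules. By part (a), $F_\ell$ of the kernel has no $H^1$, and the claim follows.

By Lemma \ref{lem-log}(c), $y$ restricts to a polynomial $y(s)$ on $X^\circ$, and $y(\eps)\in F_\ell\Gamma(\cA_\eps)$. This polynomial is divisible by $s^k$.

\smallskip
\noindent{\bf Step 2: a basis.} Choose a basis of each $F_{p-1}\Gamma(\cN_k)$, $k\ge0$. Let $y_i$ be lifts of all these vectors, $k_i$ the corresponding values of $k$, and
\[\widetilde y_i=|\eps|^{-k_i/2}\,y_i(\eps)\in F_{p-1}\Gamma(\cA_\eps).\]
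By Theorem \ref{thm-jantzen}, $(y_i(\eps),y_{i'}(\eps))_\eps=O(|\eps|^{\max(k_i,k_{i'})})$. So the Gram matrix of the $\widetilde y_i$ tends to a block diagonal matrix as $\eps\to0^-$. Up to sign, its blocks are the Gram matrices of the integral forms on the spaces $F_{p-1}\Gamma(\cN_k)$. These are invertible by the two induction hypotheses.

Thus the $\widetilde y_i$ are independent for small $\eps$. By part (a), their number is $\dim F_{p-1}\Gamma(\cA)$. By \eqref{eq-dim}, they form a basis of $F_{p-1}\Gamma(\cA_\eps)$.

\smallskip
\noindent{\bf Step 3: projecting.} Let $x$ be a lift of $x_0$ as in Step 1, with $k=0$ and $\ell=p$. Then $(x(\eps),\widetilde y_i)_\eps\to0$ for every $i$. For $k_i=0$ this holds because $x_0\perp F_{p-1}\Gamma(\cM)$, and for $k_i>0$ the pairing is $O(|\eps|^{k_i/2})$. By Step 2, there are numbers $c_i(\eps)\to0$ such that
\[x_\eps=x(\eps)-\sum_ic_i(\eps)\,\widetilde y_i\in F_p\Gamma(\cA_\eps)\]
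is orthogonal to $F_{p-1}\Gamma(\cA_\eps)$. It follows that
\begin{equation}\label{eq-limit}
(x_\eps,x_\eps)_\eps\longrightarrow(x_0,x_0).
\end{equation}
On $X^\circ$, all these sections lie in one finite dimensional subspace of $\Gamma(X^\circ,\cM^\circ)$. There the $\widetilde y_i$ stay bounded, as $s^{k_i}$ divides $y_i(s)$. Hence $x_\eps\to x_0$ on $X^\circ$.

\smallskip
\noindent{\bf Step 4: the inequality.} The restriction of $x_0$ to $X^\circ$ is nonzero, and $S$ is nondegenerate. So there are a small open set $U\subset X^\circ$, a section $a$ of $\cM$ over $U$, and $\varphi$ compactly supported in $U$, with $\langle S(a,x_0),\varphi\rangle\neq0$. Represent $a$ by a holomorphic $n$-form $u_a$.

Let $v_\eps$ be the harmonic form which Theorem \ref{thm-fund}(b) attaches to $x_\eps$. Over $X^\circ$ the deformation only replaces $h$ by $\|g\|^{2\eps}h$. So $I_\varphi$ does not depend on $\eps$, and over the support of $\varphi$ the Hodge metrics on $F_{p+n}E$ converge as $\eps\to0$. By the Cauchy--Schwarz inequality, there is a constant $C$ \emph{independent of $\eps$} with
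\[|\langle S(a,x_\eps),\varphi\rangle|^2=|I_\varphi(u_a,v_\eps)|^2\le C\|v_\eps\|^2=C\,(-1)^{p+w}(x_\eps,x_\eps)_\eps .\]
Letting $\eps\to0^-$ and using Step 3, we obtain
\[0<|\langle S(a,x_0),\varphi\rangle|^2\le C\,(-1)^{p+w}(x_0,x_0).\]
So $\Gamma(\cM)$ is polarized up to level $p$. \qed

\section{Proof of Schmid--Vilonen's conjecture}\label{sec-sv}
Corollary \ref{cor-main} follows from Theorem \ref{thm-main} and the next proposition.

\begin{proposition}\label{prop-examples}
The metric $h$ is alternating in each of the following cases.
\begin{itemize}
\item[(a)] $X$ is the variety of conjugates of $\fq$, the algebra $\fq$ acts on the fibre of $L^{-1}$ at the base point by $-\lambda-\rho(\fn)$ with $\lambda$ weakly fair, and $h$ is $G_c$-invariant.
\item[(b)] $X$ is an abelian variety, $L^{-1}$ is ample, and $h$ has translation invariant curvature.
\item[(c)] $X=\mathbb P^n$, $L=\cO(-c)$ with $c>0$, and $h$ is the Fubini--Study metric.
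\end{itemize}
\end{proposition}
\begin{proof}
(a) As $G_c$ acts transitively, it suffices to consider the base point. Let $\xi\in\fg$ act on the fibre of $\cD$ there by $P\mapsto-P\xi$. This identifies the fibre, with its order filtration, with the module $M$ of Section \ref{sec-methods}. For $\xi\in\mathrm{Lie}(G_c)$ we have $(\xi+\overline\xi)h=0$. Hence
\[Q_h(P\xi,P')+Q_h(P,P'\xi)=0,\]
and Proposition \ref{prop-dirac} applies.

(b), (c) The condition does not depend on the choice of holomorphic coordinates and trivialization. Near any point these can be chosen so that $h=e^{-|z|^2}$ or $h=(1+|z|^2)^{-c}$. Apply Example \ref{eg-alt}.
\end{proof}

When $\fq$ is a Borel subalgebra, weakly fair means dominant, and $L=\cO(-\lambda-\rho)$. So (a) proves Conjecture \ref{conj-sv}. For general $\fq$, the pull-back of a module to the full flag variety has parameter $\lambda+\rho(\fl)$, which need not be dominant. Thus (a) goes beyond the conjecture, and reaches the range in which the modules $A_\fq(\lambda)$ are unitary \cite{V84}.

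\smallskip
We finish with an application in which there is no symmetry. Let $g$ be a reduced homogeneous polynomial of degree $d$ in $n+1$ variables, with zero divisor $Z\subset\mathbb P^n$. Let $\alpha\in(0,1)$ be rational, and suppose that no root of the Bernstein--Sato polynomial of $g$ lies in $-\alpha+\mathbb Z$. The Hodge ideals $I_i=I_i(\alpha Z)$ of \cite{MP19} are defined locally by
\[F_i\big(\cO(*Z)g^{-\alpha}\big)=I_i\otimes\cO(iZ)\,g^{-\alpha}.\]
Fix integers $k\ge0$ and $e>(k+\alpha)d-n-1$. Inside the polynomials of degree $e$, we have the chain of subspaces
\[R_i=g^{k-i}\cdot H^0\big(\mathbb P^n,I_i(e-(k-i)d)\big)\qquad(0\le i\le k),\qquad R_{-1}=0 .\]

\begin{corollary}\label{cor-ideals}
Define a Hermitian form on $R_k$ by analytic continuation:
\[(P,P')=\int_{S^{2n+1}}P\,\overline{P'}\,|g|^{2s}\,d\sigma\ \Big|_{s=-k-\alpha}.\]
It is nondegenerate on every $R_i$, and has sign $(-1)^i$ on $R_i\cap R_{i-1}^\perp$.
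\end{corollary}
\begin{proof}
Put $c=e-(k+\alpha)d+n+1>0$. The elements of $\cO(*Z)g^{-\alpha}$ on the cone which are homogeneous of degree $c-n-1$ form a right module $\cM$ twisted by $\cO(-c)$. By the hypothesis on $\alpha$, it is the minimal extension of a unitary local system. So it is polarized of weight $n$, with polarization given by analytic continuation. We have $F_{i-n}\Gamma(\cM)=R_i\,g^{-k-\alpha}$ for $i\le k$, and the integral form is a positive multiple of the one displayed. Apply Theorem \ref{thm-main}(b) and Proposition \ref{prop-examples}(c).
\end{proof}

\begin{example}
Take $n=1$ and $g=z_0$, so that all $I_i$ are trivial. The monomials $z_0^az_1^b$ with $a+b=e$ are orthogonal. Their norms are positive multiples of $\Gamma(a+1-k-\alpha)/\Gamma(e+2-k-\alpha)$. This is positive for $a\ge k$ and has sign $(-1)^{k-a}$ for $a<k$, as the corollary predicts.
\end{example}

\begin{remark}
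By Theorem \ref{thm-main}(a), taking global sections is exact for the Hodge filtration. So for a mixed Hodge module, each graded piece of the weight filtration of $\Gamma(\cM)$ is a polarizable Hodge structure, in general of infinite dimension. On flag varieties, this is the consequence of the conjecture anticipated in \cite[\S1]{DV23}.
\end{remark}

\end{document}
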